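\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Affine Pavings of Hessenberg Ideal Fibers in Visible Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
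Hessenberg ideal fibers make sense in every representation of a complex reductive group. We prove that they are paved by affines in all representations arising from cyclically graded Lie algebras, with no restriction on the type. For an irreducible representation of a simple group of rank at least four, we prove that they are all paved by affines if and only if there are finitely many nilpotent orbits.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V$ be a finite-dimensional representation of a connected reductive group $G$ over $\CC$, and fix a Borel subgroup $B$. A vector $v\in V$ is \emph{nilpotent} if $0\in\overline{G\cdot v}$, and $V$ is \emph{visible} if it has finitely many nilpotent orbits. Following Goresky, Kottwitz and MacPherson \cite{GKM}, we attach to $v$ and a $B$-stable subspace $U\subset V$ the Hessenberg variety
\[ X(v,U)=\{\ gB\ |\ g^{-1}\cdot v\in U\}\subset G/B. \]
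A \emph{Hessenberg ideal} of $V$ is a $B$-stable subspace $I$ consisting of nilpotent vectors. The varieties $X(v,I)$ are the fibers of the map
\[ \pi_I:G\times^BI\longrightarrow V,\qquad (g,x)\longmapsto g\cdot x, \]
and we call them \emph{Hessenberg ideal fibers}. They are empty unless $v$ is nilpotent. For $V=\fg$ they are the varieties studied by Xue, who proved that they are paved by affines if $\fg$ has no factor of type $E_7$ or $E_8$ \cite[Theorem 3.1]{Xue}. We ask for which representations that theorem holds.

Let $\fh=\bigoplus_{i\in\ZZ/m}\fh_i$ be a graded semisimple Lie algebra. The action on $V=\fh_1$ of the connected group $G$ with Lie algebra $\fh_0$ is called a \emph{Vinberg representation}. One gets the adjoint representations for $m=1$, the isotropy representations of symmetric spaces for $m=2$, and the degree one parts of $\ZZ$-gradings for large $m$. Our two main results are the following.

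\begin{thmA}
Let $V$ be a Vinberg representation. Then $X(v,U)$ is paved by affines for every nilpotent $v\in V$ and every $B$-stable subspace $U$. In particular, all Hessenberg ideal fibers of $V$ are paved by affines.
\end{thmA}

\begin{thmB}
Let $G$ be simple of rank at least $4$, and let $V$ be irreducible. The following are equivalent.
\begin{itemize}
\item[(1)] $V$ is visible.
\item[(2)] $X(v,U)$ is paved by affines for all nilpotent $v$ and all $B$-stable $U$.
\item[(3)] Every Hessenberg ideal fiber of $V$ is paved by affines.
\item[(4)] No Hessenberg ideal fiber of $V$ has rational cohomology in odd degree.
\end{itemize}
The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ hold in every rank.
\end{thmB}

Condition (1) is known to be equivalent to $\CC[V]^G$ being a polynomial ring (Theorem~\ref{list}). Some bound on the rank is needed for $(4)\Rightarrow(1)$, since every closed subvariety of $\PP^1$ is paved by affines. We do not decide this implication in ranks $2$ and $3$. We also do not know whether (2) holds for every visible representation of every reductive group.

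The subject begins with the adjoint representation. De Concini, Lusztig and Procesi \cite{DLP} showed that Springer fibers have no odd homology, and paved them for the classical groups. Fresse \cite{Fr} and Ji and Precup \cite{JP} paved Hessenberg ideal fibers in the classical types and in type $A$ respectively, and Xue added $G_2$, $F_4$ and $E_6$. De Concini and Maffei \cite{DM} then paved the Springer fibers of $E_7$. These works leave out $E_8$. We have to treat it, because it governs $\Lambda^3\CC^9$ and the half-spin representation of $\Spin_{16}$ as well as its own adjoint representation. For Vinberg representations, Lusztig and Yun \cite[Theorem 14.10]{LY2} proved the odd vanishing of the intersection cohomology of nilpotent orbits. Pavings in some other representations are due to Mautner \cite{Ma} and Antor \cite{An}.

Our reduction of Theorem A to distinguished nilpotent elements combines the method of \cite{DLP,Xue} with the twisted centralizers used in \cite{LY1}. The computations for $E_7$ and $E_8$ split off a subobject and solve linear equations, an idea familiar from quiver Grassmannians \cite{CEFR}. For the converse we locate curves of positive genus among the torus-fixed points of Hessenberg ideal fibers. Several of them are classical models of genus one curves; see \cite{BH}.

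Section~\ref{prelim} collects the tools. Section~\ref{main} proves Theorem A and the implication $(1)\Rightarrow(2)$, and section~\ref{converse} proves $(4)\Rightarrow(1)$. The computations for $E_7$ and $E_8$ are postponed to section~\ref{E78}.

\section{Preliminaries}\label{prelim}

\subsection{Affine pavings}
All varieties are reduced. A \emph{paving} is a finite ordered partition whose initial unions are closed. A variety is \emph{paved by affines}, or simply \emph{paved}, if it has a paving by affine spaces. The empty variety is paved, and a variety with a paving by paved pieces is paved. A paved projective variety has no odd cohomology.

Sometimes we merge pieces of a paving. If $Z'\subset Z$ are closed unions of pieces, then $Z\setminus Z'$ may be used as a single piece: list first the pieces in $Z'$, then $Z\setminus Z'$, then the others.

An \emph{affine bundle} is a composition of torsors under vector bundles. A family of affine-linear systems which have constant rank and are everywhere solvable defines one. By the Quillen--Suslin theorem, affine bundles and projectivized vector bundles over paved varieties are paved.

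\begin{lemma}[{\cite[Lemmas 2.5, 2.8 and 6.6]{Xue}}]\label{tools}
\hfill
\begin{itemize}
\item[(1)] A smooth projective variety with a torus action is paved if its fixed locus is.
\item[(2)] Let $P$ be the parabolic subgroup defined by a cocharacter $\lambda$ of $G$. A smooth closed $\lambda$-stable subvariety of a $P$-orbit in $G/B$ is paved if its $\lambda$-fixed locus is.
\item[(3)] Smooth projective rational surfaces are paved.
\end{itemize}
\end{lemma}

The proof of (3) also paves $\Af^2$ blown up at finitely many points. Indeed, the blowup at one point is a line bundle over $\PP^1$, and removing a general fiber leaves an $\Af^2$ containing the other points.

\begin{lemma}\label{chain}
Let $\mathcal E_0,\dots,\mathcal E_r$ be rank two bundles on a variety $Y$, with bilinear forms $m_i$ on $\mathcal E_{i-1}\times\mathcal E_i$ taking values in line bundles. Let $Y_i$ be the locus where $m_i$ is degenerate. Suppose there are sections $\infty_i$ of $\PP(\mathcal E_i)$ such that, at every point, $m_i(\infty_{i-1},\cdot)$ is nonzero with kernel $\infty_i$. Then
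\[ \{\ (y,x_0,\dots,x_r)\ |\ x_i\in\PP(\mathcal E_{i,y}),\ m_i(x_{i-1},x_i)=0 \text{ for } 1\le i\le r\} \]
has a paving whose pieces are $\{x_0=\infty_0\}\cong Y$ and $\Af^1$-bundles over $Y_1,\dots,Y_r,Y$.
\end{lemma}

\begin{proof}
The closed sets $\{x_i=\infty_i\}$ increase with $i$. If $x_i\ne\infty_i$, then $m_i(\cdot,x_i)$ does not vanish at $\infty_{i-1}$, so $x_i$ determines $x_{i-1}\neq\infty_{i-1}$, and hence all earlier coordinates. Finally, $x_i=\infty_i$ is compatible with a given $x_{i-1}\ne\infty_{i-1}$ exactly over $Y_i$.
\end{proof}

The section $\infty_0$ determines the others. We call it the \emph{root}.

\subsection{Prehomogeneous vector spaces}

\begin{lemma}[{\cite[Lemma 2.2]{DLP}}]\label{pv}
Let a connected group $M$ act linearly on $V$ with dense orbit $M\cdot v$, and let $U\subset V$ be a subspace stable under a closed subgroup $H$. If $\{\ gH\ |\ g^{-1}\cdot v\in U\}$ is nonempty, it is smooth of codimension $\dim V/U$ in $M/H$. The stabilizer of $v$ permutes its components transitively.
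\end{lemma}

\begin{theorem}\label{dist}
Let $N$ be a distinguished nilpotent element of a reductive Lie algebra $\fm=\bigoplus\fm(i)$, graded by an $\mathfrak{sl}_2$-triple through $N$. Let $L$ be a connected group with Lie algebra $\fm(0)$. Then every Hessenberg variety $X(N,U)$ of the $L$-module $\fm(2)$ is paved.
\end{theorem}

These varieties are products over the simple factors of $\fm$. For factors other than $E_7$ and $E_8$ the statement is \cite[Theorem 2.20]{Xue}. We prove the rest in section~\ref{E78}.

\subsection{Visible representations}

\begin{theorem}[\cite{KPV,Kac}; see also {\cite[\S8]{PV}}]\label{list}
Let $V$ be a nontrivial irreducible representation of a simple group $G$. Then $V$ is visible if and only if $\CC[V]^G$ is a polynomial ring. In that case the image of $G$ is the derived group of a Vinberg representation on $V$, unless $V$ is the spin representation of $\Spin_{11}$ or $\Spin_{13}$. In rank at least $4$, the visible representations are, up to automorphisms, the adjoint representations and the following.
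\[
\begin{array}{c|l}
\SL_n&\CC^n,\ S^2\CC^n,\ \Lambda^2\CC^n;\quad \Lambda^3\CC^n\ (6\le n\le9);\quad \Lambda^4\CC^8\\
\Spin_n&\CC^n,\ S^2_0\CC^n;\quad \text{spin or half-spin for } n\le14 \text{ and } n=16\\
\operatorname{Sp}_{2n}&\CC^{2n},\ \Lambda^2_0\CC^{2n};\quad \Lambda^4_0\CC^8\\
F_4,\ E_6,\ E_7&\CC^{26},\ \CC^{27},\ \CC^{56} \text{ respectively}
\end{array}
\]
\end{theorem}

\section{Proof of the Paving Theorems}\label{main}

Theorem A follows from Theorem~\ref{dist} and the next proposition. We keep track of the rank for an induction in section~\ref{E78}.

\begin{proposition}\label{reduction}
If Theorem~\ref{dist} holds in semisimple rank at most $r$, then Theorem A holds whenever $\fh$ has rank at most $r$.
\end{proposition}

\begin{proof}
Let $\theta$ act on $\fh_i$ by $\zeta^i$, where $\zeta$ is a primitive $m$-th root of unity. The vector $v$ is a nilpotent element of $\fh$ \cite{Vi}. It lies in an $\mathfrak{sl}_2$-triple $(v,h,f)$ with $h\in\fh_0$ and $f\in\fh_{-1}$ \cite[2.3]{LY1}. Let $\lambda$ be the cocharacter of $G$ given by $h$, with weight spaces $\fg(i)$ and $V(i)$, parabolic subgroup $P$ and centralizer $L$. By $\mathfrak{sl}_2$-theory, $[\fg(i),v]=V(i+2)$ for $i\ge0$. So $P\cdot v$ is dense in $V(\ge2)$, and $L\cdot v$ is dense in $V(2)$.

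The $P$-orbits induce a paving of $X(v,U)$. Each piece is $\lambda$-stable, and it is smooth by Lemma~\ref{pv} applied to the $P$-module $V(\ge2)$. Its $\lambda$-fixed locus is a Hessenberg variety of $v$ in the $L$-module $V(2)$, which is smooth and projective. Let $S$ be a maximal torus of the reductive group $L_v$, the centralizer of the triple in $G$. The $S$-fixed locus in the flag variety of $L$ is a disjoint union of flag varieties of $C_L(S)$. By Lemma~\ref{tools}, it therefore suffices to pave the Hessenberg varieties of $v$ in the $C_L(S)$-module $V(2)^S$.

Choose $c$ with $c^2=\zeta$. The automorphism $\theta'=\theta\circ\operatorname{Ad}\lambda(c)^{-1}$ has finite order, commutes with $S$, and fixes the triple. The subalgebra $\fm\subset\fh$ fixed by $\theta'$ and $S$ is reductive, of rank at most $r$, and
\[ \fm(0)=\fg(0)^S,\qquad \fm(2)=V(2)^S. \]
The centralizer of the triple in $\fm$ is $(\operatorname{Lie}L_v)^S=\operatorname{Lie}S$, which is central in $\fm$. Thus $v$ is distinguished in $\fm$, and Theorem~\ref{dist} applies.
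\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ in Theorem B]
Only the first implication needs an argument. By Theorem~\ref{list} and Theorem A, we may assume that $V$ is the spin representation of $G=\Spin_{2n+1}$, with $n=5$ or $6$.

View $G$ as the stabilizer in $G'=\Spin_{2n+2}$ of a non-isotropic vector $u\in\CC^{2n+2}$, and $V$ as a half-spin representation of $G'$. Let $B\subset B'$ be the stabilizers of an isotropic flag $F_1\subset\dots\subset F_n\subset u^\perp$. The weights $(\pm\frac12,\dots,\pm\frac12)$ of $V$ have multiplicity one for $G$. The two simple roots $\varepsilon_n\pm\varepsilon_{n+1}$ of $G'$ together link the same pairs of weight spaces as the simple root $\varepsilon_n$ of $G$. Hence every $B$-stable $U\subset V$ is $B'$-stable. Since $G/B\subset G'/B'$ consists of the flags orthogonal to $u$, we obtain
\[ X(v,U)=X\big((v,u),\,U\oplus F_n^\perp\big)\subset G'/B'. \]

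Number the simple roots of $E_8$ as in Bourbaki. For $n=5$, the module $V\oplus\CC^{12}$ is the degree one part of the $\ZZ$-grading in which $\alpha_1,\alpha_8$ have degree one and the other simple roots have degree zero. For $n=6$, grade $E_8$ by the coefficient of $\alpha_1$. The degrees range from $-2$ to $2$, with $V$ in degree $1$ and $\CC^{14}$ in degree $-2$. So $V\oplus\CC^{14}$ is the degree one part modulo $3$.

In both cases $(v,u)$ is nilpotent: we can move $v$ towards $0$ by $G$, and then $u$ towards $0$ by the center of the degree zero group. Now apply Theorem A.
\end{proof}

\section{Representations That Are Not Visible}\label{converse}

Call a representation \emph{odd} if some Hessenberg variety $X(v,U)$, with $v$ arbitrary, has nonzero rational cohomology in odd degree. This property is unchanged by twisting with an automorphism of the group.

\subsection{An obstruction}

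\begin{lemma}\label{obstruction}
Let $L\subset G$ be a Levi subgroup. Suppose $V$ has an odd irreducible $L$-submodule $M$ on which the connected center of $L$ acts nontrivially. Then some Hessenberg ideal fiber of $V$ has odd cohomology.
\end{lemma}

\begin{proof}
Choose a cocharacter $\lambda$ with centralizer $L$ and weight $k>0$ on $M$, and choose $B$ inside the parabolic subgroup of $\lambda$. Let $X_L(v,U)$ be a Hessenberg variety of $M$ with odd cohomology. Then $I=U\oplus V(>k)$ is a Hessenberg ideal. The variety $X=X(v,I)$ is $\lambda$-stable, and $X_L(v,U)=X\cap LB/B$ is open and closed in $X^\lambda$. If $X$ had no odd cohomology, its $\CC^\times$-equivariant cohomology would be even. By the localization theorem, $X^\lambda$ would then have no odd cohomology.
\end{proof}

\begin{lemma}\label{odd}
The following representations are odd. Highest weights are written in terms of fundamental weights.
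\begin{itemize}
\item[(a)] $\SL_3$, with highest weight $(a,b)$ and $a+b\ge3$.
\item[(b)] $\SL_4$, with highest weight $(1,1,0)$ or $(0,1,1)$.
\item[(c)] $\SL_2\times\SL_3$ on $S^c\CC^2\otimes\mathfrak{sl}_3$, with $c\ge1$.
\item[(d)] $\SL_2^4$ on $(\CC^2)^{\otimes4}$, and $\SL_3^3$ on $(\CC^3)^{\otimes3}$.
\item[(e)] $\SL_2\times\SL_3\times\operatorname{Sp}_4$ on $\CC^2\otimes\CC^3\otimes\CC^4$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $v$ general. Then $X(v,U)$ is smooth, being the zero locus of a general section of the globally generated bundle with fiber $V/U$. In each case we choose $U$ so that $X(v,U)$ is a flag bundle over a nonempty curve with nef canonical bundle. Such a variety has $H^1\ne0$.

(a) Assume $a\ge b$. If $b=0$, take a plane curve of degree $a$. Otherwise $a\ge2$ and $b\ge1$. Require the section $v$ of $\mathcal O(a,b)$ to vanish to second order along the fibers of the $\PP^1$-fibration on which it has degree $a$. The relevant bundle is an extension of $\mathcal O(a,b)$ by $\mathcal O(a-2,b+1)$. Its second Chern class has degree $a(a-2)+a(b+1)+b(a-2)>0$ against $\mathcal O(0,1)$, so the curve is nonempty. Its canonical bundle is $\mathcal O(2a-4,2b-1)$.

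(b) View $v$ as an element of $S_{(2,1)}(\CC^4)^*$. Its restriction to a hyperplane $F_3$ lies in $\mathfrak{sl}(F_3)\otimes\det F_3^*$. Require this restriction to be strictly triangular for the flag in $F_3$. These five conditions define a curve. It is nonempty, since nilpotency of the restriction amounts to a quadric and a cubic equation on $F_3\in\PP^3$. The determinant of the bundle is the relative anticanonical bundle over $\PP^3$, twisted by $\mathcal O(5)$. So the canonical bundle of the curve is the pullback of $\mathcal O_{\PP^3}(1)$.

(c) Take the curve of $(t,x)\in\PP^1\times\PP^2$ such that $x$ is an eigenline of $v(t)$. The bundle is $\mathcal O(c)\boxtimes T_{\PP^2}$, and the canonical bundle is $\mathcal O(2c-2,0)$.

(d) Intersect two divisors of type $(1,1,1)$ in $(\PP^1)^3$, or three divisors of type $(1,1)$ in $\PP^2\times\PP^2$. The canonical bundles are trivial.

(e) A general tensor is the multiplication $C\otimes S^2C\to S^3C$, where $C=\CC^2$ and $S^3C$ carries a general symplectic form $\sigma$. For lines $t\subset C$, $g\subset S^2C$ and a symplectic flag $E_\bullet$, require $Cg\subset E_2$ and $tS^2C\subset E_3$. This means that $g=ts$ for some $s\in\PP(C)$ and that $Cg$ is Lagrangian; the flag $E_\bullet$ is then determined. The Pl\"ucker coordinates of $Cg$ span the quadratic forms in $g$, so the second condition defines a general conic. Its preimage under $(t,s)\mapsto ts$ is a smooth curve of type $(2,2)$.
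\end{proof}

Let $\Psi$ be the root system of a Levi subgroup, and let $\mu$ be a weight of $V$ outside the span of $\Psi$. The hypothesis of Lemma~\ref{obstruction} holds, for this Levi subgroup or a smaller one, in each of the following situations.
\begin{itemize}
\item[(P1)] $\Psi=A_2$, and $\langle\mu,\alpha^\vee\rangle\ge3$ for some $\alpha\in\Psi$.
\item[(P2)] $\Psi=A_3$, and $\mu$ restricts to $(1,1,0)$ or $(0,1,1)$.
\item[(P3)] $\Psi=A_1\times A_2$, and $\mu$ restricts to $(1;1,1)$.
\end{itemize}
Indeed, consider an irreducible constituent having the weight $\mu$. For (P1) it is as in (a). For (P2) and (P3), either it is as in (b) and (c) respectively, or its highest weight satisfies (P1) for some $A_2\subset\Psi$.

\subsection{Proof of $(4)\Rightarrow(1)$}
Let $V$ be irreducible and not visible, with highest weight $\Lambda$. We go through the complement of the list in Theorem~\ref{list} and check that Lemma~\ref{obstruction} applies. Recall that the dominant weights below $\Lambda$, and their conjugates, are weights of $V$.

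\smallskip\noindent$\bullet$ \emph{$\SL_n$ with $n\ge5$.}
Write $\Lambda=(\Lambda_1,\dots,\Lambda_n)$. Suppose first that $\Lambda_1-\Lambda_n\ge3$. The root $\alpha=\varepsilon_1-\varepsilon_n$ lies in several subsystems $A_2$, so $\Lambda$ satisfies (P1) unless $\Lambda=a\alpha$ with $a\ge2$. In that case use the weight $a\varepsilon_1-\varepsilon_2-(a-1)\varepsilon_n$.

If $\Lambda_1-\Lambda_n=2$, then up to duality $\Lambda=(1^p,0^r,(-1)^q)$ with $p\ge q\ge1$. Since $V$ is not in the list, $p\ge2$, and $r=0$ forces $q\ge2$ and $p\ge3$. When $r=0$, pass to the lower weight $(1^{p-1},0^2,(-1)^{q-1})$. In all cases $V$ has a weight beginning with $(1,1,0,-1)$. It satisfies (P2), because its other coordinates differ from the mean $\frac14$ of these four.

There remain $\Lambda^3\CC^n$ with $n\ge10$, and $\Lambda^k\CC^n$ with $4\le k\le n/2$ and $n\ge9$. Use the constituents (d) given by three blocks of size $3$, respectively four blocks of size $2$. The center acts nontrivially, since a coordinate is left over.

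\smallskip\noindent$\bullet$ \emph{Types $B_n$, $C_n$ and $D_n$ with $n\ge4$.}
Suppose $\Lambda$ has integer coordinates. Then $\sum|\Lambda_i|\ge3$. In type $B$, or if this sum is odd, $\Lambda$ dominates $(1,1,1,0,\dots)$. Otherwise it dominates $(1,1,1,1,0,\dots)$ if $n\ge5$, and $(2,1,1,0)$ if $n=4$; here we use that $(1,1,1,\pm1)$ is in the list. In the first two cases, a weight beginning with $(1,1,0,-1)$ satisfies (P2) for $\operatorname{GL}_4$. In the last case, $(2,0,-1,1)$ satisfies (P1) for $\operatorname{GL}_3$.

If $\Lambda$ is half-integral and not minuscule, it dominates one of $(\frac32,\frac12,\dots,\frac12,\pm\frac12)$. After a diagram automorphism if necessary, $V$ has a weight beginning with $(\frac32,\frac12,-\frac12,-\frac12)$, and (P2) holds.

For the spin representation of $B_n$ with $n\ge7$, use (e) on the coordinate blocks $\{1,2\}$, $\{3,4,5\}$, $\{n-1,n\}$. The center acts nontrivially, since three half-odd integers have nonzero sum. For the half-spin representations of $D_n$ with $n\ge9$, use (d) with four blocks of size $2$.

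\smallskip\noindent$\bullet$ \emph{Type $F_4$.}
We use the description of the order on dominant weights in \cite{St}. The weight $\Lambda$ dominates $\omega_3=\frac12(3,1,1,1)$. Its conjugate $\frac12(3,1,-1,1)$ pairs to $1$ with each of the coroots of $\varepsilon_2-\varepsilon_3$, $\varepsilon_4$ and $\frac12(1,-1,-1,-1)$. Unlike these simple roots, it is not orthogonal to $(2,1,1,0)$. So (P3) holds.

\smallskip\noindent$\bullet$ \emph{Types $E_6$, $E_7$ and $E_8$.}
Here $\Lambda$ dominates one of $\omega_3$, $\omega_5$, $\omega_1+\omega_6$ for $E_6$, one of $\omega_2$, $\omega_6$ for $E_7$, and $\omega_1$ for $E_8$. Each is the only dominant weight of its length in its class modulo the root lattice. The lengths are those of the sums $\nu+\alpha$, where $\nu$ is a root or a weight of a minuscule representation, and $\alpha$ is a root orthogonal to $\nu$.

Take $\alpha=\varepsilon_1+\varepsilon_2$ in a Levi subsystem $D_5$. Take $\nu=\varepsilon_3+\varepsilon_4$, or a minuscule $\nu$ restricting to a half-spin weight $(\frac12,-\frac12,\dots)$. Thus $V$ has a weight restricting to $(1,1,1,1,0)$ or $(\frac32,\frac12,\pm\frac12,\pm\frac12,\pm\frac12)$. As in type $D_5$, a conjugate satisfies (P2). \qed

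\section{Type $E_7$ and $E_8$}\label{E78}

We prove Theorem~\ref{dist} first for $E_7$ and then for $E_8$. By Proposition~\ref{reduction}, Theorem A is available in smaller rank. Write $X=X(N,U)$ and assume $X\neq\emptyset$. It is smooth by Lemma~\ref{pv}. It has no odd cohomology by \cite[3.6--3.9]{DLP}, so its components of dimension one are projective lines.

\subsection{Computational setups}
The module $\fm(2)$ has one irreducible summand for each simple root of weight $2$, and $U$ is the sum of its intersections with these summands. If $U$ contains a summand, then $X$ is a Hessenberg variety for the graded Levi subalgebra obtained by deleting that root, and so it is paved. Assume from now on that $U$ contains no summand of dimension greater than one. The summands of dimension one lie in $U$, and we ignore them.

The weighted diagrams are listed in \cite[Chapter 5]{Ca}. For the regular orbits, the orbits $(a_1)$, $(a_2)$, $(a_3)$, and $E_8(a_4)$, the number of summands is at least the dimension of the flag variety of $L$. So $X$ is finite. For the other orbits except $E_8(a_7)$, the module $\fm(2)$ is the sum of $\Hom(C\otimes K,E)$, where $\dim C=2$, and the following summands.
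\[
\begin{array}{c|c|c|c}
\text{orbit}&\dim K&\dim E&\text{further summands}\\ \hline
E_7(a_4),\ E_8(b_4)&2&3&K,\ E^*\\
E_8(a_5)&2&3&K,\ \Hom(E,\CC^2)\\
E_7(a_5),\ E_8(b_5)&3&3&E^*\\
E_8(a_6)&3&3&\Hom(E,\CC^2)\\
E_8(b_6)&3&4&E^*
\end{array}
\]
Since $N$ lies in the dense orbit, we may take it to be general. Write its first component as a multiplication $C\times K\to E$. A point of $X$ includes a line $t\subset C$ and flags $K_\bullet$, $E_\bullet$, subject to conditions
\begin{equation}\label{R}
R_i\subset E_i,\qquad R_i=tK_k+CK_l,
\end{equation}
where $l\le k$ are nondecreasing functions of $i$.

A summand $E^*$ gives a fixed hyperplane $\Pi$ and a condition $E_m\subset\Pi$ with $m\ge1$. A summand $\Hom(E,\CC^2)$ gives a fixed line $\eta\subset E$, its kernel. The flag in $\CC^2$ is then a variable plane $\Pi\supset\eta$, and the condition is one of
\[ (\alpha)\ E_1=\eta,\qquad(\beta)\ E_2=\Pi,\qquad(\gamma)\ E_1\subset\Pi. \]
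In case $(\alpha)$, the plane $\Pi$ is either free or equal to $E_2$, and we omit it.

\subsection{The case $\dim K=2$}
The multiplication is $C\times C\to S^2C$, and the summand $K$ forces $K_1$ to be a fixed line $g$.

If $R_2=tg$, identify $t$ with the point $tg$ of $\PP(Cg)$. Then $X$ is defined by incidences with $Cg$ and with the fixed $\Pi$ or $\eta$. A maximal torus of $\operatorname{GL}(E)$ preserves these two subspaces and acts on $X$ with finitely many fixed points.

Otherwise $E_2=R_2$ is determined by $t$. Then $X$ is closed in the ruled surface of pairs $(t,E_1)$, or, in case $(\gamma)$, in the irreducible rational surface of triples $(t,E_1,\Pi)$ with $E_1\subset E_2\cap\Pi$. In either case Lemma~\ref{tools} applies.

\subsection{The case $\dim K=\dim E=3$}
Here $K=E=\CC^3$, and $t$ acts by a diagonal matrix whose entries are pairwise independent linear forms in $t$. Let $e$ be the first basis vector, and let bars denote images modulo $e$. Choose a coordinate on $\PP(C)$ so that $t=\infty$ kills $e$, and use $t=\infty$ to identify $\bar K$ with $\bar E$. We may assume that a finite $t$ acts on $\bar K$ by $\operatorname{diag}(t,t-1)$.

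Pave by the position of $e$ in the two flags, and by whether $t=\infty$. Let $g\subset\bar K$ and $h\subset\bar E$ be the lines of the induced flags. Let $E_n$ be the largest member of $E_\bullet$ not containing $e$. It is the graph of a linear form $x$ on $\bar E_n$. Likewise $K_\bullet$ gives a linear form $x'$.

The conditions \eqref{R} amount to $R_n\subset E_n$ together with $\bar R_i\subset\bar E_i$ for all $i$. The latter define a subvariety $F\subset(\PP^1)^3$ of triples $(t,g,h)$. Write $R_n=tK_k+CK_l$. Unless the piece is empty, the former condition determines $x'$ on $\bar K_k$ (for $t\neq\infty$) or on $\bar K_l$ (for $t=\infty$), and it requires
\[ x(J)=0,\qquad J=\begin{cases}\bar K_l&\text{if } t\ne\infty,\\ \bar K_k&\text{if } t=\infty.\end{cases} \]
On each piece, $J$ is identically $0$, $g$ or $\bar E$.

Now impose the remaining condition. A fixed $\Pi$ is the graph of a form $\xi$ on $\bar E$; put $h_0=\ker\xi$. A fixed $\eta$ is spanned by $e+\bar\eta$; put $h_0=\CC\bar\eta$. After scaling, $h_0=[1:1]$.
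\begin{itemize}
\item The condition $E_1\subset\Pi$ requires $n\ge1$ and $x|_h=\xi|_h$. This gives affine bundles over $\{h\not\subset J\}$ and $\{h=h_0\subset J\}$.
\item The condition $E_2=\Pi$, for fixed $\Pi$, requires $n=2$ and $x=\xi$. The base is $\{J\subset h_0\}$.
\item In case $(\alpha)$, we need $n\ge1$, and the base is $\{h=h_0\not\subset J\}$.
\item In case $(\beta)$, the base is $\{h=h_0\}$ if $n\le1$. If $n=2$, the equation is $x(\bar\eta)=1$ and the base is $\{h_0\not\subset J\}$.
\item In case $(\gamma)$, $\Pi$ is determined if $n=0$ or $h\subset J$, since then $E_1\ne\eta$. Otherwise the closed part $e\in\Pi$ has base $\{h=h_0\not\subset J\}$. On its complement, $\Pi$ is the graph of a form $\xi$ with $\xi(\bar\eta)=1$ and $x|_h=\xi|_h$, and the base is $\{h\not\subset J\}$.
\end{itemize}

So it suffices to pave the parts $t=\infty$ and $t\ne\infty$ of $F$, and their subsets
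\[ g=h,\quad g\ne h,\quad g=h_0,\quad g\ne h_0,\quad h=h_0,\quad g=h=h_0,\quad g\neq h=h_0. \]
This is clear if $F=(\PP^1)^3$. If $F$ is defined by more than one equation, then $tg=0$, $t\bar K\subset h$ or $Cg\subset h$ holds on it. So two of the three coordinates lie in finite sets, and the claim is again clear.

The last possibility is the surface $tg_2h_3=(t-1)g_3h_2$, where $g=[g_2:g_3]$ and $h=[h_2:h_3]$. Its part at $t=\infty$ is the line $g=h$. On the finite part, $\{g=h\}$ consists of two affine lines, and $\{g\ne h\}$ is $\PP^1\times\PP^1$ minus the diagonal. The sets $\{g=h_0\}$ and $\{h=h_0\}$ are affine lines on which $g\ne h$. Finally, writing $g=[u:u+1]$ shows that $\{g\ne h_0\}$ is $\Af^2$ blown up at two points. All of these are paved.

\subsection{The case of $E_8(b_6)$}
Let $C=\langle x,y\rangle$, $K=S^2C$ and $E=S^3C$, with the usual multiplication. Let $\Pi$ be the kernel of the sum of the coefficients of $x^3$ and $y^3$. Put
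\[ g=K_1,\qquad o=\CC xy,\qquad D_u=\{\ q\in K\ |\ uq\in\Pi\}\quad(u\in\PP(C)). \]
Then $u\mapsto D_u$ identifies $\PP(C)$ with the pencil of planes through $o$. Moreover $D_t\ne tC$, and $Cg\subset\Pi$ if and only if $g=o$. Let $\Sigma$ be the irreducible rational surface of triples $(t,s,h_1)$, where $h_1$ is a line in $sC\cap D_t$. We distinguish cases according to the expression \eqref{R} for $R_3$.

\subsubsection{Each $R_i$ is $0$, $tK_k$ or $Cg$, or else $m=3$}\label{constant}
Over each of the two cells of $\PP(C)$, take the Schubert cells of $K_\bullet$ relative to $o\subset D_t$. In the first situation, $R_i$ and $R_i\cap\Pi$ have constant rank on each cell. For any such chain of subbundles over an affine space, the flags $E_\bullet$ form a paved variety, as follows.

Choose a section $e\notin\Pi$ lying in every $R_i$ that is not contained in $\Pi$, and identify $E/e$ with $\Pi$. Fix the largest $n$ with $e\notin E_n$. We need $n\ge m$ and $R_n\subset\Pi$. The flag $\bar E_\bullet$ is subject to the Schubert conditions $\bar R_i\subset\bar E_i$, and $E_n$ is the graph of a form vanishing on $\bar E_m+R_n$. This is a vector bundle over each Schubert cell relative to a flag refining $\bar R_\bullet$.

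If $m=3$, then $R_3\subset\Pi$ is a Schubert condition on $K_\bullet$, and the same argument works unless $R_2=Cg+tK_2$. In that case $t$ divides $g=o$, and $\dim X\le1$. From now on $m\le2$.

\subsubsection{$R_3=CK_2$}\label{transport}
The bound $\dim R_3\le3$ forces $K_2=uC$, $g=us$ and $E_3=uK$ for some $u,s\in\PP(C)$. Write $E_i=uh_i$. The conditions are $h_m\subset D_u$ and inclusions of $ts$, $tC$, $sC$ in the $h_i$. Let the diagonal torus of $\SL(C)$ act naturally on $t$, $s$ and $h_\bullet$, and on $u$ through its action on the pencil $D_u$. This is an action on $X$ with finitely many fixed points.

\subsubsection{$R_3\supset Cg+tK$}\label{osc}
Now $E_3=tK$ and $g=ts$. Write $E_i=th_i$. If the condition $sC\subset h_2$ is absent, the fiber over $t$ is defined by incidences among $K_\bullet$, $h_\bullet$ and the two distinct planes $tC$, $D_t$. So $X$ is a product over each cell of $\PP(C)$, and a maximal torus of $\operatorname{GL}(K)$ acts on the smooth fiber with finitely many fixed points. If $h_2=sC$ is required, then $X$ is a closed subvariety of $\Sigma$, or a $\PP^1$-bundle over one.

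\subsubsection{$R_3=Cg+tK_2$}
Consider the varieties
\begin{gather*}
Y=\{(t,K_\bullet,E_3)\ |\ R_3\subset E_3\},\qquad Y'=Y\cap\{g\subset D_t\},\\
Y''=\{\text{points of } Y' \text{ with a plane } H \text{ such that } tg\subset H\subset E_3\cap\Pi\}.
\end{gather*}
We first pave $Y\setminus Y'$, $Y'$ and $Y''$ by Lemma~\ref{chain}. The base consists of pairs $(t,g)$, and the bundles are $K/g$, $E/Cg$ and, for $Y''$, also $\Pi/tg$. The first form degenerates where $g=ts$, with kernel $sC/g$. The second degenerates where $g=o$.

For $Y\setminus Y'$, over a cell of $\PP(C)$, the base is an affine space and the degenerate locus is a coordinate hyperplane. Choose a complement to $sC/g$ along this hyperplane, and pull it back to get a root.

For $Y'$ and $Y''$, over the cell $t\ne\CC y$, use the root $K_2=g+\CC x^2$. It satisfies the hypothesis of the lemma, because $x^2$ and $tx$ do not lie in $D_t$. The two degenerate loci are sections over this cell. Over $t=\CC y$, use $y^2$ instead.

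There are four possibilities for $R_2$.

\smallskip\noindent$\bullet$ $R_2=Cg+tK_2$. Then $g=ts$ and $K_2=sC$, while $E_3\supset tsC$ is free. So $X$ is a $\PP^1$-bundle over a smooth closed subvariety $X'\subset\Sigma$, which is paved.

\smallskip\noindent$\bullet$ $R_2=tK_2$. The closed part $E_3=tK$ was treated in \ref{osc}. The rest of the locus $g\subset tC$ has $K_2=sC$, and is an $\Af^1$-bundle over $X'$.

Where $g\not\subset tC$, the space $E_3$ is determined; write $E_1=th_1$. If $m=2$ or $R_1\ne0$, then $g$ ranges over the affine line $\PP(D_t)\setminus\PP(tC)$, and at most a free $\PP^1$ remains. Otherwise the condition is $h_1\subset K_2\cap D_t$. For $h_1=D_t\cap tC$ we get an $\Af^2$-bundle over $\PP(C)$. For the other $h_1$, choosing $h_1$, $K_2$, $g$ in turn gives a tower with fibers $\Af^1$, $\PP^1$, $\Af^1$.

\smallskip\noindent$\bullet$ $R_2=Cg$. Write $E_1=ug$. If $m=2$, then $g=o$, and the diagonal torus acts naturally. If $m=1$ and $R_1=0$, the condition is $g\subset D_u$, and the torus acts as in \ref{transport}. Both actions have finitely many fixed points. In the remaining case $u=t$ and $X=Y'$.

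\smallskip\noindent$\bullet$ $R_2\subset tg$. Over the cells of $Y\setminus Y'$, argue as in \ref{constant}, with $E_3$ in place of $R_3$. Now work over $Y'$.

For $m=2$, the part $tg\subset E_2$ is $Y''$ or a $\PP^1$-bundle over it. Its complement is empty unless $R_2=0$. In that case it is a tower with fibers $\Af^2$, $\PP^1$ over $\{E_3=\Pi\}\cong\PP^1$.

For $m=1$, the part $E_1=tg$ is a $\PP^1$-bundle over $Y'$. On its complement, which is empty unless $R_1=0$, put $H=E_1+tg$. The choice of $E_1$ gives an $\Af^1$-bundle over $Y''$, and $E_2$ is either $H$ or free.

\subsection{The case of $E_8(a_7)$}
Here $N$ is a general four-dimensional space $A$ of skew forms on $E=\CC^5$. The variety $X$ consists of the flags $(A_\bullet,E_\bullet)$ with
\[ A_i(E_r,E_s)=0\quad\text{for all }(i;r,s)\in\cS, \]
where $\cS$ is a lower set, for the componentwise order, of triples with $r<s$.

\subsubsection{A pencil of conics}
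Since $\operatorname{Gr}(2,5)\subset\PP^9$ has codimension three, $\PP(A)$ contains a finite nonempty set of forms of rank two. They are permuted transitively by the stabilizer of $A$, by Lemma~\ref{pv}. Fix one of them, $\omega$. We may assume that the pair $(A,\omega)$ is general.

Put $K=\ker\omega$. Restriction to $K$ and a volume form identify $A/\omega$ with $\Lambda^2K^*\cong K$. For $z\in E$, define a bilinear form on $K$ by
\[ \beta_z(y,k)=\alpha(z,k),\qquad\text{where }\alpha\in A\text{ lifts } y. \]
For $z\in K$ this is $\det(y,z,k)$, so these $\beta_z$ run over all skew forms. The symmetric part of $\beta_z$ depends only on $z$ modulo $K$. It gives a general pencil of conics $Q_t=\{q_t=0\}$ in $\PP(K)$, indexed by $t\in\PP(E/K)$. The pencil has four base points and three singular members.

Fix a base point $b$. Write a singular member as $\ell\cup\ell'$ with $b\in\ell$, and denote its node by $n$. The variety
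\[ \cT=\{(t,x,x')\ |\ x,x'\in Q_t,\ x\ne x'\} \]
has the following paving.
\begin{gather*}
\cT_1=\{x,x'\in\ell\},\qquad \cT_2=\{x=b,\ q_t(x,x')\ne0\},\qquad \cT_3=\{x\in\ell\setminus b,\ x'\in\ell'\setminus n\},\\
\cT_4=\{x\in\ell'\setminus n,\ x'\in\ell'\},\qquad \cT_5=\{q_t(x,b)\ne0,\ q_t(x,x')\ne0\}.
\end{gather*}
Projection from a smooth point of a conic identifies the complement of the tangent line in the conic with $\Af^1$. Hence each $\cT_i$ is paved, and we have the following facts.
\begin{itemize}
\item[(T1)] On $\cT_2$, $\cT_3$, $\cT_5$, the point $x'$ is not a node, and $q_t(x,x')=0$ only if $x=n$. In each of them, the locus where $Q_t$ is singular and the locus where $x$ is a base point are paved.
\item[(T2)] On $\cT_1$, $\cT_4$, we have $q_t(x,x')=0$. In each of them, the loci $x=n$ and $x'=n$, and the locus where $x$ is a base point, are disjoint unions of affine lines.
\end{itemize}

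\subsubsection{Strata and cores}
Pave $X$ by the least $j$ with $\omega\in A_j$, and by the indices $p<p'$ at which the image of $E_\bullet$ in $E/K$ grows. The images of the $A_i$ form a flag $A'_\bullet$ in $K$, and the $E_i\cap K$ form a flag $F_\bullet$. Put $a=A'_1$ and $f=F_1$.

Choose a basis adapted to $A_\bullet$ with $\omega$ in position $j$. Choose a basis adapted to $E_\bullet$ with vectors $z,z'$ in positions $p,p'$ and the other three in $K$. Let $t$ be the class of $z$ in $\PP(E/K)$.

If $(j;p,p')\in\cS$, the stratum is empty. Otherwise the equations $\alpha(z,z')=0$ merely fix some of the lifts from $A/\omega$ to $A$. Up to an affine bundle, we are left with
\begin{equation}\label{mu}
\beta_z(A'_i,F_l)=0\ \text{ for }(i,l)\in\mu,\qquad \beta_{z'}(A'_i,F_l)=0\ \text{ for }(i,l)\in\mu',
\end{equation}
for lower sets $\mu'\subset\mu\subset\{1,2,3\}^2$, and with some \emph{determinant conditions} $\det(A'_i,F_l,F_{l'})=0$. The satisfiable determinant conditions are conjunctions of $a\subset F_2$, $a=f$ and $A'_2=F_2$.

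Pave further by the relative position of $A'_\bullet$ and $F_\bullet$, and take a basis of $K$ adapted to both. Say that $\mu$ \emph{covers} an ordered pair $(k,k')$ of basis vectors if \eqref{mu} requires $\beta_z(k,k')=0$, and similarly for $\mu'$. The skew parts of $\beta_z$ and $\beta_{z'}$ can be changed freely by moving $z$ and $z'$ along $K$. So the piece is an affine bundle over its \emph{core}, the variety of triples $(t,A'_\bullet,F_\bullet)$ in the given position such that:
\begin{itemize}
\item $q_t(k,k')=0$ whenever $\mu$ covers both $(k,k')$ and $(k',k)$;
\item the whole pencil vanishes on $(k,k')$ whenever $\mu'$ covers both.
\end{itemize}
Let $\delta=\{(i,l)\ |\ i+l\le4\}$.

\begin{lemma}\label{cores}
The core is paved if $a=f$, if $A'_2=F_2$, or if $\mu\ne\delta$.
\end{lemma}

\begin{proof}
We may assume $(3,3)\notin\mu$, since $q_t\neq0$. We speak of points and lines in $\PP(K)$, and call a line $D\ni a$ tangent at $a$ if $q_t(a,D)=0$. Let $\mathcal Q=\{(t,x)\ |\ x\in Q_t\}$, the plane blown up at the four base points.

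(i) \emph{$a=f$ and $A'_2=F_2$.} If there is no condition on the line, the core is a $\PP^1$-bundle over $\PP^1\times\PP^2$, over $\mathcal Q$, or over four copies of $\PP^1$. If the line is only required to be tangent to $Q_t$, the core is $\mathcal Q$ blown up at the three nodes, or four copies of $\PP^1$. Any further condition confines $t$, and also the point or the line, to a finite set. The core then consists of disjoint projective lines and points.

(ii) \emph{$a=f$ and $A'_2\ne F_2$.} If one of the lines is unconstrained, the core is an $\Af^1$-bundle over a variety as in (i). Otherwise both lines are tangent, so $a$ is a node. We are left with two distinct lines through $a$, each either free or confined to a finite set. This is paved.

(iii) \emph{$a\ne f$ and $A'_2=F_2$.} If $(2,2)\in\mu$, the line lies in $Q_t$. We have two distinct points on it, each either free or confined to a finite set. If $(2,2)\notin\mu$, each point is free, on $Q_t$, or a base point, and there is no other condition. A free point contributes a fiber $\PP^2\setminus\text{point}$. The other cores are $\cT$, copies of $\mathcal Q$ minus one exceptional curve, and copies of $\PP^1$. The second of these is the union of $\Af^1$ and a three-point blowup of $\Af^2$.

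(iv) \emph{$a\in F_2$ and $f\notin A'_2$.} If $(3,1)\notin\mu$, then $f$ is free, and we get an $\Af^2$-bundle over a variety as in (i). If $(1,3)$ or $(2,2)$ is not in $\mu$, then $A'_2$ is free, and we get an $\Af^1$-bundle over a variety as in (iii). So let $\mu\supsetneq\delta$. Then $f\in Q_t$, and $A'_2$ is tangent at $a$. If $(2,3)\in\mu$, then $A'_2\subset Q_t$; the point $a$ lies on this line, and $f$ lies on the other component minus the node. If only $(3,2)\in\mu$, then $F_2\subset Q_t$ and $a$ is the node, while $f$ and $A'_2$ range over affine lines. In both cases any further condition confines one of the two independent factors to a finite set. The position with the two flags exchanged is symmetric.

(v) \emph{Opposite flags.} They amount to a triangle $a$, $c=A'_2\cap F_2$, $f$. If $\delta\not\subset\mu$, one vertex is free, and we get an $\Af^2$-bundle over a variety as in (iii). Otherwise we may assume by symmetry that $(2,3)\in\mu$. Then $a,c$ are distinct points of one component of $Q_t$, and $f$ lies on the other component minus the node. Each is otherwise free or confined to a finite set.
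\end{proof}

\subsubsection{The strata with $\mu=\delta$}
By Lemma~\ref{cores}, we need only consider the open part $a\ne f$. We may assume that the only possible determinant condition is $a\subset F_2$. If $f$ precedes $z$ in the basis of $E$, then $(i,l)\in\mu$ implies the condition $\det(A'_i,F_1,F_l)=0$. The same holds for $z'$ and $\mu'$. Since $(1,3)\in\mu$, it follows that $p=1$.

We claim that we may assume
\begin{equation}\label{small}
\mu'\subset\{(1,1),(1,2),(2,1)\}.
\end{equation}
If \eqref{small} fails, then $\cS$ contains $(1;2,5)$, $(2;2,4)$ or $(3;2,3)$. Each of these forces $A_3$ to contain a form of rank two. For the first this is clear. For the second, some member of $A_2$ vanishes on $E_4$. For the third, the pencil of $3\times3$ matrices $A_3\times E_3\times E/E_3\to\CC$ has a singular member, so some member of $A_3$ vanishes on a hyperplane.

Each component of $X$ then has a fixed form of rank two in $A_3$. Taking that form as $\omega$, we need only pave the closed set $j\le3$. There, $(3,1)\in\mu$ is a condition on $A_4\ni\omega$, so $f$ precedes $z'$. This excludes $(1,3)$ and $(2,2)$ from $\mu'$. Finally, $(3,1)\in\mu'$ would give a three-dimensional subspace isotropic for all of $A$. That imposes twelve conditions on a six-dimensional Grassmannian, which is impossible for general $A$. The claim follows.

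Two of the equations for $\mu=\delta$ read $\beta_z(a,K)=\beta_z(K,f)=0$. For $a\ne f$ they are solvable exactly when $a,f\in Q_t$, and they then determine $z$. Define
\[ \cW=\{(t,A'_\bullet,F_\bullet)\ |\ (t,a,f)\in\cT,\ \beta_z(A'_2,F_2)=0\}. \]
Let $\cW^\circ\subset\cW$ be the open set $f\not\subset A'_2$, and $\cW'\subset\cW$ the closed set $a\subset F_2$. We pave both in Lemmas~\ref{first} and \ref{second}. Exchanging the two flags identifies $\cW\setminus\cW^\circ$ with $\cW'$, so $\cW$ is paved as well.

This settles most strata.
\begin{itemize}
\item If $\mu'\subset\{(1,1)\}$, we get an affine bundle over $\cW$ or $\cW'$.
\item If $(1,2)\in\mu'$, the part $a\subset F_2$ is paved. Indeed, in position (iv) the point $a$ is a base point, $A'_2$ is the tangent line, and $f\in Q_t\setminus A'_2$. This core is an $\Af^1$-bundle over four projective lines. If moreover $(2,1)\notin\mu'$, the part $a\not\subset F_2$ is empty or an affine bundle over a copy of $\cW^\circ$.
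\item Symmetrically, if $(2,1)\in\mu'$, the part $f\subset A'_2$ is paved. If moreover $(1,2)\notin\mu'$ and there is no determinant condition, the rest is an affine bundle over $\cW^\circ$.
\end{itemize}

Two exceptional situations remain, each with $(2,1)\in\mu'$ and $f\not\subset A'_2$.
\begin{itemize}
\item[(E1)] $(1,2)\in\mu'$, and there is no determinant condition. Then $z'$ precedes $f$, so $p'=2$, and this forces $j=4$.
\item[(E2)] $(1,2)\notin\mu'$, and $a\subset F_2$ is required. Here $p'=2$ would imply $(1,2)\in\mu'$, and $p'\ge4$ would imply $A'_2=F_2$. So $p'=3$, and this forces $j\ge3$.
\end{itemize}
Reading off $\cS$ from these data, we find that it is generated by
\[ (1;1,5),\quad(1;2,4),\quad(2;1,4),\quad(2;2,3),\quad(3;1,2) \]
and a subset $\cS'$ of $\{(3;1,3),(4;1,2)\}$. Situation (E1) occurs only for $\cS'=\{(3;1,3)\}$.

For each of these four sets $\cS$, we now pave a union $Z$ of pieces which contains all the exceptional ones. In each case $Z$ is the difference of two closed unions of pieces, so it may be used as a single piece. This will finish the proof of Theorem~\ref{dist}.

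\subsubsection{The remaining varieties}

\begin{lemma}\label{first}
The variety $\cW^\circ$ is paved. For $\cS'=\{(3;1,3)\}$, so is the open set
\[ Z=\{p=1,\ p'\le3,\ f\not\subset A'_2\}\subset X. \]
\end{lemma}

\begin{proof}
On $Z$ we have $E_3=\langle z,f,z'\rangle$ and $j=4$, and $Z$ maps to $\cW^\circ$. Conversely, take a point of $\cW^\circ$. The equation $\beta_{z'}(A'_2,f)=0$ determines $E_3$, because $f\not\subset A'_2$. Then $E_4=E_3+F_2$, and $A_\bullet$ is determined by $A_3(z,z')=0$. It remains to choose the line $\rho=E_2/E_1$ in $E_3/E_1$, subject to $\beta_\rho(a,F_2)=0$. The space $E_3/E_1$ maps isomorphically onto
\[ \mathcal E=\{\ u\in E\ |\ \beta_u(a,f)=0\}/\langle z,a\rangle, \]
which is a rank two bundle on $\cT$.

Thus $Z$ is the open part $A'_2\ne a+f$ of a chain as in Lemma~\ref{chain}. The bundles are $K/a$, $K/f$, $\mathcal E$, and the forms are $\beta_z$ and $(k,u)\mapsto\beta_u(a,k)$. Omitting the last link gives $\cW^\circ$. Pave $\cT$ with $(x,x')=(a,f)$.

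Over $\cT_2$, $\cT_3$, $\cT_5$, take the root $a+f$. The form $\beta_z(f,\cdot)=2q_t(f,\cdot)$ is nonzero by (T1), and its kernel is the tangent line at $f$. The second form degenerates exactly when $a$ is a base point, with kernel $a+f$. By (T1), this is then not the tangent line at $f$. So Lemma~\ref{chain} applies.

The first form degenerates when $\beta_z$ has rank one, which forces $Q_t$ to be singular. Conversely, if $Q_t$ is singular, then $a$ and $f$ lie on different components. By uniqueness, $\beta_z$ is the tensor product of their equations, of rank one. Both degenerate loci are therefore paved, by (T1).

Over $\cT_1$, $\cT_4$, complete $a,f$ to a basis $a,f,e$, and write $A'_2=\langle a,e+\sigma f\rangle$. If $F_2=\langle f,e+\tau a\rangle$, the equation is
\[ q_t(e,e)+2\sigma q_t(f,e)+2\tau q_t(a,e)=0. \]
It defines an $\Af^1$-bundle, since $a$ and $f$ are not both nodes. If $F_2=a+f$, the equation says that $a$ is the node, and $\sigma$ is free. In both cases $\rho$ is determined, since a node is not a base point. We conclude by (T2).
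\end{proof}

\begin{lemma}\label{second}
The variety $\cW'$ is paved. So are the subsets
\begin{align*}
Z&=\{p=1,\ j\ge2,\ a\ne f\}&&\text{for }\cS'\ni(4;1,2),\\
Z&=\{p=1,\ p'\ge3,\ j=4,\ a\ne f\}&&\text{for }\cS'=\emptyset.
\end{align*}
\end{lemma}

\begin{proof}
On $Z$, all of $A$ vanishes on $E_2=\langle z,f\rangle$. So $Z$ maps to $\cT$. A point of $\cT$ determines $E_1$, $E_2$, $A_1$ and
\[ E_4=\{\ u\in E\ |\ \beta_u(a,f)=0\}. \]
We have $E_4\cap K=a+f$. Hence $\omega(z,E_4)\ne0$, so $\omega\notin A_2$, and $A_2$ is determined by its image $y\in\PP(K/a)$. The remaining data are $y$, $\nu=E_3/E_2\in\PP(E_4/E_2)$ and $\gamma=A_3/A_2\in\PP(A/A_2)$. The equations are
\[ q_t(y,a)=0,\qquad\beta_\nu(y,f)=0,\qquad\gamma(z,\nu)=0. \]
The third is present only if $(3;1,3)\in\cS'$. When it is absent, $\gamma$ contributes a fiber $\PP^1$, or a fiber $\PP^1\setminus\omega$ if $\cS'=\emptyset$. The first equation alone defines $\cW'$. So it suffices to pave the varieties given by the first one, two or three variables and equations. Pave $\cT$ with $(x,x')=(f,a)$.

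Over $\cT_2$, $\cT_3$, $\cT_5$, each equation in turn has a unique solution. For the first, $a$ is not a node. The second is nonzero at $\nu=a$ unless $y=f$. In that case $f$ is a node by (T1), so it is not a base point, and $\nu\mapsto\beta_\nu(f,f)$ is nonzero. The third is nonzero at $\gamma=\omega$ unless $\nu=a$. In that case it is given by the nonzero form $2q_t(\cdot,a)$.

Over $\cT_1$, $\cT_4$, the following pieces form a paving.
\begin{itemize}
\item $y=f$, $\nu=a$, $\gamma=\omega$. This is a copy of the base.
\item $y=f$, $\nu=a$, $\gamma\ne\omega$. This is an $\Af^1$-bundle over the locus $a=n$.
\item $y=f$, $\nu\ne a$. Then $\gamma$ is determined, and we get an $\Af^1$-bundle over the locus where $f$ is a base point.
\item $y\ne f$. Then $\nu\ne a$ and $\gamma$ are determined, and we get an $\Af^1$-bundle over the locus $a=n$.
\end{itemize}
If $\gamma$ is omitted, delete the second piece. If $\nu$ is also omitted, delete the third as well. All the bases are paved by (T2).
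\end{proof}

\end{document}
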